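\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,mathrsfs,microtype,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
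\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbb P}

\title[$D$-affinity of flag varieties]{Frobenius summands and $D$-affinity of flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Haastert showed that projective spaces and $\SL_3/B$ remain $D$-affine in
characteristic $p$, and Kashiwara and Lauritzen showed that $\Gr(2,5)$ does
not. We determine all $D$-affine flag varieties in every positive
characteristic. They are the products of projective spaces, odd-dimensional
quadrics and flag varieties of groups of rank two. In particular the answer is
independent of $p$, and it includes every flag variety of type $G_2$. For the
positive cases we follow extension classes through a finite family of bundles
that is closed under Frobenius pushforward. On quadrics the transitions are
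read off from Jordan blocks on a truncated polynomial ring. The socle of such
a ring gives the obstruction in all the negative cases.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth variety over an algebraically closed field $k$, and let
$D=D_X$ be Grothendieck's sheaf of differential operators. By a
\emph{$D$-module} we mean a left $D$-module that is quasi-coherent over
$\cO_X$. The variety $X$ is \emph{$D$-affine} if every $D$-module is generated
over $D$ by its global sections and has no higher cohomology. Taking global
sections then identifies $D$-modules with modules over the ring $\Gamma(X,D)$.
In characteristic zero every flag variety $G/P$ is $D$-affine, by the
localization theorem of Beilinson and Bernstein \cite{BB}.

The problem of deciding which flag varieties are $D$-affine in characteristic
$p>0$ goes back to Haastert \cite{Haastert}. He proved that generation by
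global sections persists, and that $\PP^n$ and $\SL_3/B$ are $D$-affine.
Andersen and Kaneda \cite{AK} obtained a partial vanishing theorem for
$\Sp_4/B$, and Samokhin \cite{Samokhin} proved that this variety is $D$-affine
for odd $p$. Langer \cite{Langer} treated quadrics of odd dimension $n$ for
$p\ge n$. In the other direction, Kashiwara and Lauritzen \cite{KL} found that
$\Gr(2,5)$ is not $D$-affine. R\k{a}czka \cite{Raczka} recently showed the
same for quadrics of even dimension at least four when $p$ is odd. Our main
result settles the problem.

\begin{theorem}\label{thm:A}
Let $k$ have characteristic $p>0$. A flag variety over $k$ is $D$-affine if and
only if it is a product of varieties from the following list:
\begin{enumerate}
\item projective spaces;
\item smooth quadrics of odd dimension;
\item the five-dimensional adjoint variety of $G_2$;
\item the full flag varieties $\SL_3/B$, $\Sp_4/B$ and $G_2/B$.
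\end{enumerate}
\end{theorem}

To our knowledge, neither the adjoint variety of $G_2$ nor $G_2/B$ was known
to be $D$-affine in any positive characteristic. The odd quadrics with $p<n$,
and $\Sp_4/B$ with $p=2$, also lie outside the results above. The negative
statement holds for all $p$. It covers, for instance, the Lagrangian
Grassmannian of $\Sp_6$ and the variety of incident points and planes in
$\PP^3$.

The classification shows that Schubert varieties detect every failure of
$D$-affinity. It also limits the flag varieties on which high Frobenius
pushforwards can be tilting bundles.

\begin{theorem}\label{thm:B}
Let $X$ be a flag variety in characteristic $p>0$.
\begin{enumerate}
\item $X$ is $D$-affine if and only if $H^i_Y(X,\cO)=0$ for every Schubert
variety $Y\subset X$ and every $i>\codim Y$.
\item If $X$ is not one of the varieties in Theorem~\ref{thm:A}, then
$F^e_*\cO$ has nonzero higher self-extensions for all large $e$.
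\end{enumerate}
\end{theorem}

Self-extensions at a finite level do not by themselves obstruct $D$-affinity.
They occur on odd quadrics in small characteristic, by Achinger
\cite{Achinger}, and in type $G_2$, by Kaneda \cite{Kaneda}. What matters is
whether they survive further pushforward. In the two essential cases we can
say how quickly they disappear.

\begin{theorem}\label{thm:C}
\leavevmode
\begin{enumerate}
\item Let $p$ and $n\ge3$ be odd. On the smooth quadric of dimension $n$, let
$\cS$ be the spinor bundle of slope $1/2$, and let $\xi_t$ span
$\Ext^1(\cS(t),\cS(t-1))$. Then $F^e_*\xi_t=0$ whenever $p^e\nmid 2t+n$.
\item Let $p\ge5$. On the adjoint variety of $G_2$, the map
\[
 F_*\colon\Ext^i(F^e_*\cO,F^e_*\cO)\longrightarrow
 \Ext^i(F^{e+1}_*\cO,F^{e+1}_*\cO)
\]
is zero for all $i>0$ and $e\ge0$.
\end{enumerate}
\end{theorem}

\subsection*{The method}
Our starting point is Lyle's computation of the Frobenius multiplicities of
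$\Gr(2,n)$ \cite{Lyle}, which builds on the work of Raedschelders, \v Spenko
and Van den Bergh \cite{RSVdB}. There all iterates of Frobenius are controlled
by a single transition rule on a finite family of modules independent of $p$.
The syzygy summands are located by Tate cohomology, using Jordan blocks and the
$\SL_2$ fusion rule on a truncated polynomial ring. We apply this idea to the
extension classes between summands, in place of their multiplicities. The
proof has four parts.
\begin{enumerate}
\item As in \cite{KL}, our obstruction is local cohomology along a Schubert
variety. We choose the variety so that its complement contracts onto a smaller
flag variety. The socle of the truncated polynomial ring in the normal
directions then carries a nonzero class.
\item On a quadric, the fusion rule forces all short Jordan blocks of the
quadratic form to be centered. This confines the transitions between spinor
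extensions to $2t+n\mapsto(2t+n)/p$.
\item On the adjoint variety of $G_2$, the interior lattice points of a polygon
give a Frobenius-closed family of eight bundles. For $p\ge5$ we split their
extensions with the Casimir operator, as in \cite{BB}, and with a partial trace
in the manner of Bernstein \cite{Bernstein}.
\item An induction along the Weyl group shows that $G/B$ is $D$-affine as soon
as $G/P$ is $D$-affine for every minimal parabolic $P\ne B$.
\end{enumerate}

Section~\ref{sec:stable} translates $D$-affinity into a statement about
extensions. Sections~\ref{sec:obstruction}--\ref{sec:full} carry out the four
parts in order, and Section~\ref{sec:full} ends with the proofs of
Theorems~\ref{thm:A} and~\ref{thm:B}. The adjoint variety in characteristic
two needs an explicit decomposition, which is given in
Appendix~\ref{app:two}.

\subsection*{Preliminaries and conventions}
From now on $k$ has characteristic $p>0$, $F$ is the absolute Frobenius, and
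$q=p^e$. A flag variety is a quotient $G/P$, with $G$ semisimple and simply
connected and $P$ a reduced parabolic subgroup containing a Borel subgroup
$B$. The roots of $B$ are negative, and $B^+$ is the opposite Borel subgroup.
A simple root is \emph{marked} if it is not a root of the Levi factor of $P$. A
positive root \emph{involves} a simple root if the corresponding coefficient
is nonzero.

We use the following facts from \cite{BK}. Flag varieties are Frobenius split,
and they are projectively normal with respect to every ample line bundle. Line
bundles with dominant weight have no higher cohomology (Kempf vanishing).
Schubert varieties are Cohen--Macaulay. Our reference for representations is
\cite{Jantzen}. For a bundle $A$, we write $\add A$ for the class of direct
summands of finite sums of copies of $A$.

\section{Differential operators and stable extensions}\label{sec:stable}
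This section collects known reductions; compare \cite{Haastert,KL,Langer}.
The sheaf $D$ is the union of its subsheaves $\sHom_{\cO^q}(\cO,\cO)$. For
vector bundles $A$ and $A'$ we therefore have
\begin{equation}\label{eq:stable}
 \EE^i(A,A'):=\varinjlim_e\Ext^i(F^e_*A,F^e_*A')
 =H^i(X,A'\otimes D\otimes A^\vee),
\end{equation}
where the transition maps are induced by the exact functor $F_*$. These groups
have long exact sequences in both variables, and
$\EE^i(A,A')=\EE^i(F_*A,F_*A')$.

Haastert's generation theorem \cite{Haastert} says that every $D$-module on
$G/B$ is generated over $D$ by its global sections. The same then holds on
$G/P$. Indeed, let $\pi\colon G/B\to G/P$ be the projection, and let
$\cM'\subset\cM$ be the submodule generated by the global sections. Then
$\pi^*\cM'$ is a $D$-submodule of $\pi^*\cM$ containing all global sections,
so $\cM'=\cM$ by faithful flatness.

\begin{proposition}\label{prop:formal}
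Let $X$ and $X'$ be flag varieties.
\begin{enumerate}
\item $X$ is $D$-affine if and only if $\EE^i(\cO,\cO)=H^i(X,D)$ vanishes for
all $i>0$.
\item $X\times X'$ is $D$-affine if and only if both factors are.
\item Let $h\colon X'\to X$ be a projection $G/P'\to G/P$, or a finite
morphism through which the Frobenius of $X$ factors. If $X'$ is $D$-affine,
then so is $X$.
\item If $X$ is $D$-affine and $Y\subset X$ is a closed Cohen--Macaulay
subvariety, then $H^i_Y(X,\cO)=0$ for $i>\codim Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
Every $D$-module $\cM$ is a quotient of a free $D$-module, say with kernel
$\cM'$. If $D$ has no higher cohomology, then $H^i(\cM)$ embeds in
$H^{i+1}(\cM')$ for $i>0$. Descending induction on $i$ gives (1), and (2)
follows from the K\"unneth formula.

In (3), $\cO_X$ is a direct summand of $Rh_*\cO_{X'}$, by Kempf vanishing in
the first case and Frobenius splitting in the second. Hence $H^i(X,\cM)$ is a
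summand of $H^i(X',h^*\cM)$, and $h^*\cM$ is a $D$-module.

In (4), put $c=\codim Y$. By Peskine and Szpiro \cite[III.4.1]{PS}, the local
cohomology sheaves $\mathcal H^j_Y(\cO)$ vanish for $j\ne c$. Thus
$H^i_Y(X,\cO)=H^{i-c}(X,\mathcal H^c_Y(\cO))$, and $\mathcal H^c_Y(\cO)$ is a
$D$-module.
\end{proof}

On $\PP^n$ the bundle $F^e_*\cO$ is a sum of line bundles $\cO(-j)$ with
$0\le j\le n$. It has no higher self-extensions, so part~(1) recovers the
$D$-affinity of projective space.

\section{The obstruction}\label{sec:obstruction}
\subsection{A class in the socle}
Let $X=G/P$, and fix a simple root $\beta$. Let $L$ be the Levi subgroup whose
simple roots are all those other than $\beta$. Write $Z\subset X$ for the
$L$-orbit of the base point and $X^\circ$ for its $LB^+$-orbit. Then $Z$ is a
flag variety and $X^\circ$ is open. The center of $L$ contracts $X^\circ$ onto
$Z$ along an affine-space bundle $\psi\colon X^\circ\to Z$. Let $N$ be the
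normal bundle of $Z$.

\begin{lemma}\label{lem:socle}
Suppose that $d=\dim Z$ is positive and that $\det N$ is ample. Then
$H^{d+1}_{X\setminus X^\circ}(X,\cO)\ne0$.
\end{lemma}
\begin{proof}
The contraction grades $\psi_*\cO_{X^\circ}$. Locally on $Z$ this algebra is a
polynomial ring $\cO_Z[t_1,\dots,t_r]$ in variables of positive degree, and the
ideal of $Z$ is $I=(t_1,\dots,t_r)$. The quotient by $I^{[q]}$ is a truncated
polynomial ring. Its piece of highest degree is locally spanned by
$(t_1\cdots t_r)^{q-1}$, and it is isomorphic to $(\det N)^{1-q}$. We obtain an
$\cO_Z$-linear surjection $\psi_*\cO_{X^\circ}\to(\det N)^{1-q}$. Since
$H^d(Z,-)$ is right exact, there is a surjection
\[
 H^d(X^\circ,\cO)\longrightarrow H^d\bigl(Z,(\det N)^{1-q}\bigr).
\]
The target is nonzero for large $q$, by Serre duality. As $H^d(X,\cO)=0$, the
source embeds in the stated local cohomology group.
\end{proof}

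\begin{example}
In $\Gr(2,4)$, let $Y\cong\PP^2$ be the locus of planes containing a fixed
vector. Its complement is a vector bundle over $Z=\Gr(2,3)\cong\PP^2$, and
$\det N=\cO(1)$. Thus $H^3_Y(\Gr(2,4),\cO)\ne0$, although $Y$ is smooth of
codimension two. So $\Gr(2,4)$ is not $D$-affine for any $p$. For odd $p$ this
conclusion is due to R\k{a}czka \cite{Raczka}.
\end{example}

\subsection{Maximal parabolics}
Let $G$ be simple. Call a simple root $\alpha$ \emph{extremal} if the Dynkin
diagram is a path starting at $\alpha$ in which only the last edge may be
multiple. The extremal roots are the ends of $A_n$, the first nodes of $B_n$
and $C_n$, and both nodes in rank two. Marking one extremal root gives a
projective space, an odd-dimensional quadric, or the adjoint variety of $G_2$.

\begin{proposition}\label{prop:maximal}
Suppose that $P$ has one marked root $\alpha$, and that $\alpha$ is not
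extremal. Then there is a Schubert variety $Y\subset X$ with
$H^i_Y(X,\cO)\ne0$ for some $i>\codim Y$.
\end{proposition}
\begin{proof}
Walk along the diagram from $\alpha_1=\alpha$. Since $\alpha$ is not extremal,
we reach a first node $\alpha_{c-1}$, with $c\ge2$, at which one of the
following happens:
\begin{enumerate}
\item[(a)] $\alpha_{c-1}$ has two further neighbors $\beta$ and $\beta'$;
\item[(b)] the edge just crossed is multiple, and $\alpha_{c-1}$ has a further
neighbor $\beta$.
\end{enumerate}
Put $\alpha_c=\beta$, form $Z$ and $X^\circ$ for this root, and let
$Y=X\setminus X^\circ$. By Lemma~\ref{lem:socle} it suffices to check three
statements.

\smallskip\noindent\emph{$Y$ is a Schubert variety of codimension $c$.}
The cells $B^+wP/P$ are indexed by the minimal coset representatives $w$, and
they have codimension $\ell(w)$. Such a cell lies in $Y$ exactly when $s_\beta$
occurs in a reduced word for $w$. Read this word from the right. It starts with
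$s_\alpha$. The first occurrence of any other reflection comes after an
occurrence of a neighboring reflection, since otherwise it could be commuted
to the right end. The diagram is a tree, so the first occurrences of
$s_{\alpha_1},\dots,s_{\alpha_c}$ come in this order. Thus $Y$ is the closure
of the cell of $s_{\alpha_c}\cdots s_{\alpha_1}$.

\smallskip\noindent\emph{We have $\dim Z\ge c$.}
The dimension of $Z$ is the number of positive roots involving $\alpha$ but not
$\beta$. The sums $\alpha_1+\dots+\alpha_j$ with $j<c$ give $c-1$ of them. In
case~(a) the root $\alpha_1+\dots+\alpha_{c-1}+\beta'$ is one more. In case~(b)
the roots $\alpha_1,\dots,\alpha_{c-1}$ span a system of type $B$ or $C$ and
rank at least two, and its highest root is one more.

\smallskip\noindent\emph{The bundle $\det N$ is ample.}
The variety $Z$ has Picard rank one. The degree of $\det N$ is
$\sum\langle\gamma,\alpha^\vee\rangle$, summed over the positive roots
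$\gamma$ involving both $\alpha$ and $\beta$. The set of all positive roots
involving $\beta$ is stable under $s_\alpha$. Hence the degree also equals
$-\sum\langle\gamma,\alpha^\vee\rangle$, summed over the positive roots
involving $\beta$ but not $\alpha$. Each pairing in this last sum is
nonpositive, and the pairing for $\gamma=\alpha_2+\dots+\alpha_c$ is negative.
\end{proof}

\subsection{Incidence varieties}
In rank at least three, only type $A$ has two extremal roots.

\begin{proposition}\label{prop:incidence}
Let $X\subset\PP^n\times(\PP^n)^\vee$ be the variety of incident points and
hyperplanes, with $n\ge3$. Then there is a Schubert variety $Y\subset X$ with
$H^i_Y(X,\cO)\ne0$ for some $i>\codim Y$.
\end{proposition}
\begin{proof}
Write $X=\{\sum_{i=0}^nx_iy_i=0\}$, and put
\[
 Y_1=\{x_0=x_1=0\},\qquad Y_2=\{y_2=\dots=y_n=0\}.
\]
Then $Y_1$, $Y_2$ and $Y_1\cap Y_2$ are Schubert varieties of codimensions $2$,
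$n-1$ and $n$. The complement of $Y_1\cup Y_2$ is the open set $X^\circ$
attached to the second simple root, and $Z=\PP^1\times\PP^{n-2}$. Since
$\omega_X=\cO(-n,-n)$, adjunction gives $\det N=\cO(n-2,1)$, which is ample.
By Lemma~\ref{lem:socle}, the middle term of the Mayer--Vietoris sequence
\[
 H^n_{Y_1}(X,\cO)\oplus H^n_{Y_2}(X,\cO)\longrightarrow
 H^n_{Y_1\cup Y_2}(X,\cO)\longrightarrow H^{n+1}_{Y_1\cap Y_2}(X,\cO)
\]
is nonzero. So one of the three outer groups is nonzero.
\end{proof}

\section{Frobenius pushforward on odd quadrics}\label{sec:quadrics}
Let $X$ be a smooth quadric of odd dimension $n\ge3$. We assume that $p$ is odd
until the last paragraph of this section. Put
\[
 S=k[x_1,\dots,x_{n+2}],\qquad f=\sum x_i^2,\qquad R=S/(f),\qquad
 Q=S/(x_1^p,\dots,x_{n+2}^p).
\]
Let $\Delta$ be a simple module for the Clifford algebra of $f$. Clifford
multiplication gives a linear map
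$\varphi\colon S(-1)\otimes\Delta\to S\otimes\Delta$ with $\varphi^2=f$. Its
cokernel is the spinor module $\Sigma$, whose sheaf is $\cS$. The class $\xi_t$
is represented by the sequence
\[
 0\longrightarrow\cS(t-1)\longrightarrow\Delta\otimes\cO(t)
 \longrightarrow\cS(t)\longrightarrow0.
\]

Every graded maximal Cohen--Macaulay $R$-module is a sum of shifts of $R$ and
$\Sigma$, and the stable endomorphism ring of $\Sigma$ is $k$
\cite{BEH,Knorrer}. Consequently the twists of $\cO$ and $\cS$ form a family
closed under taking summands of Frobenius pushforwards. For $0<i<n$, the
groups $\Ext^i$ between these bundles can be computed over $R$, since the
modules have depth $n+1$. The only nonzero ones are
\begin{equation}\label{eq:spinorext}
 \Ext^i(\cS(t),\cS(t-i))=k\cdot\xi_{t-i+1}\cdots\xi_{t-1}\xi_t.
\end{equation}

\subsection{Jordan blocks}
The middle degree of $Q$ is $m=(n+2)(p-1)/2$. On $Q\otimes\Delta$ the operator
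$\varphi$ has degree one and satisfies $\varphi^{2p}=0$. We decompose this space
into Jordan blocks with homogeneous bases.

\begin{lemma}\label{lem:blocks}
Every Jordan block of $\varphi$ of length less than $2p$ contains a vector of
degree $m$.
\end{lemma}
\begin{proof}
Consider first the operator $f$ on $Q$. Multiplication by $x^2$ on
$k[x]/(x^p)$ has two blocks, of lengths $(p+1)/2$ and $(p-1)/2$. The degrees in
each are symmetric about $(p-1)/2$. Regard these blocks as simple
$\SL_2$-modules on which $x^2$ is the raising operator. Their highest weights
are less than $p$, so they are tilting modules. Taking tensor products makes
$Q$ a tilting module, with raising operator $f$ and with weight equal to degree
minus $m$.

The indecomposable tilting module $T(j)$ is simple for $j\le p-2$, and it is
free over $k[f]/(f^p)$ for $j\ge p-1$. Hence the degrees in every $f$-block of
length less than $p$ are symmetric about $m$. By the Krull--Schmidt theorem,
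this holds for every homogeneous decomposition of $Q\otimes\Delta$ into
$f$-blocks.

A $\varphi$-block of length $j<2p$ splits into $f$-blocks of lengths
$\lceil j/2\rceil$ and $\lfloor j/2\rfloor$. One of these lengths lies between
$1$ and $p-1$. So the interval of degrees occupied by the $\varphi$-block
contains $m$.
\end{proof}

\begin{lemma}\label{lem:window}
If $\cS(u)$ is a summand of $F_*\cS(t)$, then $m-p+1\le t-pu\le m$.
\end{lemma}
\begin{proof}
Put $S'=k[x_1^p,\dots,x_{n+2}^p]$. The pair $(\varphi,\varphi^{2p-1})$ is a
graded matrix factorization of $f^p$ over $S'$, with cokernel $\Sigma$. It is
therefore a direct sum of trivial factorizations and shifted spinor
factorizations. The entries of the latter are linear in the $x_i^p$. The
bundle $F_*\cS(t)$ corresponds to the $S'$-module $\bigoplus_j\Sigma_{t+pj}$.
A summand $\cS(u)$ thus comes from a spinor factorization with generators in
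degree $d=t-pu$ and relations in degree $d+p$.

Reduce modulo the $x_i^p$. The resulting two-periodic complex computes the Tate
cohomology groups
\[
 \ker\varphi^{2p-1}/\im\varphi\qquad\text{and}\qquad
 \ker\varphi/\im\varphi^{2p-1}
\]
of $Q\otimes\Delta$. The differentials vanish on our spinor summand. It
therefore contributes to the first group in degree $d$ and, because $\varphi$
has degree one, to the second in degree $d+p-1$. The first group is spanned by
the lowest vectors of the blocks of length less than $2p$, and the second by
their highest vectors. Lemma~\ref{lem:blocks} gives $d\le m\le d+p-1$.
\end{proof}

Complete lists of the summands of these pushforwards were obtained by Langer
\cite{Langer} and Achinger \cite{Achinger}. We need only the inequality above.

\subsection{The transition rule}
\begin{proof}[Proof of Theorem~\ref{thm:C}(1)]
Decompose $F_*\cS(t)$ and $F_*\cS(t-1)$ into indecomposable bundles. By
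\eqref{eq:spinorext}, $F_*\xi_t$ is a matrix whose entries are multiples of
classes $\xi_u$. If $\xi_u$ occurs, then $\cS(u)$ is a summand of $F_*\cS(t)$
and $\cS(u-1)$ is a summand of $F_*\cS(t-1)$. Lemma~\ref{lem:window} gives
\[
 m-p+1\le t-pu\qquad\text{and}\qquad t-pu+p-1\le m.
\]
Hence $t-pu=m-p+1=n(p-1)/2$, that is, $2t+n=p(2u+n)$. By iteration, $\xi_u$
can occur in $F^e_*\xi_t$ only if $2t+n=p^e(2u+n)$.
\end{proof}

\begin{proposition}\label{prop:quadric}
Smooth quadrics of odd dimension are $D$-affine for every $p$.
\end{proposition}
\begin{proof}
Let $p$ be odd. Since $n$ is odd, $2t+n$ is never zero, so each $\xi_t$ is
killed by an iterate of $F_*$. The functor $F_*$ respects Yoneda products, and
\eqref{eq:spinorext} gives $\EE^i(\cO,\cO)=0$ for $0<i<n$. The sheaf $D$ has
the order filtration, whose quotients are the divided powers of the tangent
bundle. These are globally generated and $H^n(X,\cO)=0$, so $H^n(X,D)=0$ as
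well. Now apply Proposition~\ref{prop:formal}(1).

For $p=2$, write $X$ as $z^2=\sum x_iy_i$. Its Frobenius factors through the
finite morphism $\PP^n\to X$ given by
$(x_i,y_i)\mapsto(x_i^2,y_i^2,\sum x_iy_i)$. Apply
Proposition~\ref{prop:formal}(3).
\end{proof}

\section{The adjoint variety of \texorpdfstring{$G_2$}{G2}}\label{sec:G2}
Let $G$ have type $G_2$, with short simple root $\alpha$ and long simple root
$\beta$. We write weights in the basis of fundamental weights, so that
$\alpha=(2,-1)$ and $\beta=(-3,2)$. The adjoint variety $X=G/P$ has marked root
$\beta$. For $a\ge0$, let $E(a,b)$ be the direct image on $X$ of the line
bundle of weight $(a,b)$ on $G/B$. With $\cU=E(1,-1)$ we have
\[
 \cU^\vee=\cU(1),\qquad E(a,b)=\Sym^a\cU^\vee\otimes\cO(b),\qquad
 \omega_X=\cO(-3).
\]
In every characteristic, $E(a,b)\otimes E(a',b')$ has a homogeneous filtration
with quotients
\begin{equation}\label{eq:CG}
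 E(a+a'-2j,\,b+b'+j),\qquad 0\le j\le\min(a,a').
\end{equation}
The seven-dimensional module $V=H^0(X,\cU^\vee)$ has a good filtration over the
Levi factor. So $V\otimes\cO$ has a homogeneous filtration whose quotients,
from top to bottom, are
\begin{equation}\label{eq:V}
 E(1,0),\qquad E(2,-1),\qquad E(1,-1).
\end{equation}

Fix a Frobenius splitting, and write $F^e_*\cO=\cO\oplus C_e$, where
$C_e=\bigoplus_{j<e}F^j_*C_1$. For $i>0$, Kempf vanishing and duality give
$H^i(F^e_*\cO)=0$ and $\Ext^i(F^e_*\cO,\cO)=H^i(\omega_X^{1-q})=0$. Thus
\begin{equation}\label{eq:dropO}
 \Ext^i(F^e_*\cO,F^e_*\cO)=\Ext^i(C_e,C_e)\qquad(i>0).
\end{equation}

\subsection{A Frobenius-closed family}
Let $\Pi$ be the Minkowski sum of the segments $[0,-\gamma]$, where $\gamma$
runs over the five positive roots involving $\beta$. In the coordinates
$(a,h)$, with $h=a+2b$, these roots are $(\pm3,1)$, $(\pm1,1)$ and $(0,2)$. The
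vertices of $\Pi$ are then
\[
 (0,0),\quad(\pm3,-1),\quad(\pm4,-2),\quad(\pm4,-4),\quad(\pm3,-5),\quad(0,-6).
\]
The weights are the integer points with $a\equiv h\pmod2$. The vertices are the
only weights on the boundary. There are eight interior weights with $a\ge0$.
We list them in the original coordinates, together with the value of
$\kappa=a(a+2)+3h(h+6)$:
\begin{equation}\label{eq:eight}
\begin{array}{c|l}
 \kappa&\text{weights }(a,b)\\\hline
 -24&(0,-1),\ (1,-2),\ (0,-2)\\
 -16&(2,-2),\ (2,-3)\\
 -12&(1,-1),\ (3,-3),\ (1,-3)
\end{array}
\end{equation}
Let $L_P(\nu)$ be the simple $P$-module of highest weight $\nu$. Let
$\mathscr I$ be the class of vector bundles having a finite filtration whose
quotients are associated with modules $L_P(\nu)$, for $\nu$ in
\eqref{eq:eight}. The filtration need not be homogeneous. For $p\ge5$ these
quotients are the eight bundles $E(\nu)$.

\begin{lemma}\label{lem:closed}
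For every $p$, the class $\mathscr I$ is closed under $F_*$ and contains all
the $C_e$.
\end{lemma}
\begin{proof}
Let $A$ be the bundle of a $P$-module $M$, and let $G_1$ be the Frobenius
kernel of $G$. Identify the Frobenius morphism with $G/P\to G/G_1P$. Then
$F_*A$ is associated with $\Ind_P^{G_1P}M$. The character of this module is
that of $M$ multiplied by
$\prod_\gamma(1+e^{-\gamma}+\dots+e^{-(p-1)\gamma})$.

Each composition factor has the form $L(\lambda)\otimes L_P(\nu)^{[1]}$, with
$L(\lambda)$ a restricted simple $G$-module. It contributes $\dim L(\lambda)$
copies of the bundle of $L_P(\nu)$. The weights of $L(\lambda)$ have average
zero, so
\[
 \nu\in\tfrac1p\operatorname{conv}(\text{weights of }M)+\tfrac{p-1}p\,\Pi.
\]
If the weights of $M$ are interior points of $\Pi$, then so is $\nu$. As $F_*$
is exact, $\mathscr I$ is closed under $F_*$.

If $M=k$, then $\nu$ cannot be a nonzero vertex, so it is interior or zero.
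For $\nu=0$ the weights of $L(\lambda)$ lie in $(p-1)\Pi$ and average to its
vertex $0$, which forces $\lambda=0$. The weight zero occurs only once, in the
submodule giving $\cO\subset F_*\cO$. Hence $C_1\in\mathscr I$, and so
$C_e\in\mathscr I$.
\end{proof}

\subsection{Splitting by the Casimir operator}
Assume $p\ge5$. Let $\cD$ be the sheaf of crystalline differential operators,
that is, the enveloping algebra of the tangent sheaf $T_X$. Put
\[
 \cD(A,A')=A'\otimes\cD\otimes A^\vee
 =\sHom_{\cD}(A\otimes\cD,A'\otimes\cD),
\]
where the homomorphisms are those of right $\cD$-modules. This sheaf is exact
in each bundle. Crystalline operators act $\cO^p$-linearly, so there is a
factorization
\begin{equation}\label{eq:factor}
 F_*\colon\Ext^i(A,A')\longrightarrow H^i(X,\cD(A,A'))\longrightarrow
 \Ext^i(F_*A,F_*A').
\end{equation}
Call $A$ \emph{admissible} if $A\otimes\cD$ is a direct summand of a finite sum
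of copies of $\cO(-1)\otimes\cD$.

\begin{lemma}\label{lem:acyclic}
If $A$ and $A'$ are admissible, then $H^i(X,\cD(A,A'))=0$ for $i>0$.
\end{lemma}
\begin{proof}
We may take $A=A'=\cO(-1)$. The order filtration then has quotients
$\Sym^jT_X$. We use a theorem of Kumar, Lauritzen and Thomsen
\cite[Theorem~2]{KLT}: in good characteristic,
$\Sym^jT_{G/B}\otimes\cO(\lambda)$ has no higher cohomology when
$\langle\lambda,\gamma^\vee\rangle\ge-1$ for all positive roots $\gamma$. The
primes $p\ge5$ are good for $G_2$, and the condition holds for $\lambda=0$ and
$\lambda=\alpha$. The relative tangent bundle of $\pi\colon G/B\to X$ is
$\cO(\alpha)$. The claim follows from the exact sequence
\[
 0\to\Sym^{j-1}T_{G/B}\otimes\cO(\alpha)\to\Sym^jT_{G/B}
 \to\pi^*\Sym^jT_X\to0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:admissible}
The eight bundles $E(\nu)$ in \eqref{eq:eight} are admissible.
\end{lemma}
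\begin{proof}
Normalize the invariant form on $\operatorname{Lie}G$ so that short roots have
square length $4$. It is nondegenerate over $\mathbb Z[1/6]$. Let
$\Omega=\sum x_ix^i$ be the Casimir element, where $x_i$ and $x^i$ are dual
bases. For a homogeneous bundle $A$, the Lie algebra acts on the right
$\cD$-module $A\otimes\cD$, compatibly with homogeneous maps of bundles.

On local sections of $E(\nu)$, the element $\Omega$ acts by the scalar
$(\nu,\nu+2\rho)=\kappa(\nu)$, where $\rho=(1,1)$. A crystalline operator of
order less than $p$ is determined by its action on local sections. So $\Omega$
acts on $E(\nu)\otimes\cD$ by the same scalar. On $V$ it acts by $24$.

Suppose that $A$ is homogeneous and admissible. Then $V\otimes A$ is
admissible, being isomorphic to $A^{\oplus7}$ as a bundle. Suppose also that
$V\otimes A$ has a homogeneous filtration by bundles $E(\nu)$, and that some
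value of $\kappa$ in $k$ is taken by just one quotient. The corresponding
generalized eigenspace of $\Omega$ on $(V\otimes A)\otimes\cD$ is a direct
summand isomorphic to $E(\nu)\otimes\cD$. So that quotient is admissible. The
three values in \eqref{eq:eight} are distinct in $k$, because $p\ge5$.

Take $A=\cO(-1)$. By \eqref{eq:V}, the bundles $E(1,-1)$, $E(2,-2)$ and
$E(1,-2)$ are admissible. Next take $A=E(1,-2)$. By \eqref{eq:CG}, the
quotients have weights
\[
 (2,-2),\quad(0,-1),\quad(3,-3),\quad(1,-2),\quad(2,-3),\quad(0,-2).
\]
Only $(3,-3)$ has $\kappa=-12$, so $E(3,-3)$ is admissible.

To reach $\cO(-2)$, consider $V\otimes\cO(-2)$. Its quotients are $E(1,-2)$,
$E(2,-3)$ and $E(1,-3)$. Therefore
\[
 \varepsilon=\tfrac1{96}(\Omega+16)(\Omega+12)
\]
is an idempotent with image isomorphic to $E(1,-2)\otimes\cD$. View it as a
$7\times7$ matrix of endomorphisms of $\cO(-2)\otimes\cD$. The Casimir scalars
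of $V$ and $\cO(-2)$ cancel, so $\Omega=2\sum x_i\otimes x^i$ on this module.
We have $\operatorname{tr}_V(x)=0$ and $\operatorname{tr}_V(xy)=12(x,y)$. The
constant is $7\cdot24/14$ in characteristic zero, and the identity holds over
$\mathbb Z[1/6]$. The matrix traces are thus
\[
 \operatorname{tr}\Omega=0,\qquad
 \operatorname{tr}\Omega^2=4\cdot12\cdot(-24)=-1152,\qquad
 \operatorname{tr}\varepsilon=\frac{-1152+7\cdot192}{96}=2.
\]
Each diagonal entry of $\varepsilon$ factors through $E(1,-2)\otimes\cD$, and
their sum is invertible. Hence $\cO(-2)\otimes\cD$ is a summand of
$(E(1,-2)\otimes\cD)^{\oplus7}$, and $\cO(-2)$ is admissible. Taking
$A=\cO(-2)$ now gives $E(2,-3)$ and $E(1,-3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(2)]
By Lemmas~\ref{lem:closed} and~\ref{lem:admissible}, $C_e$ has a finite
filtration with admissible quotients. By Lemma~\ref{lem:acyclic}, the sheaf
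$\cD(C_e,C_e)$ has no higher cohomology. The assertion follows from
\eqref{eq:factor} and \eqref{eq:dropO}.
\end{proof}

\begin{proposition}\label{prop:adjoint}
The adjoint variety of $G_2$ is $D$-affine for every $p$.
\end{proposition}
\begin{proof}
For $p\ge5$, use Theorem~\ref{thm:C}(2) and Proposition~\ref{prop:formal}(1).
For $p=3$, the special isogeny of $G_2$ exchanges the two maximal parabolics,
and its square is Frobenius. The Frobenius of $X$ therefore factors through a
finite morphism from the five-dimensional quadric. Apply
Propositions~\ref{prop:quadric} and~\ref{prop:formal}(3). The case $p=2$ is
Proposition~\ref{prop:two}.
\end{proof}

\section{Full flag varieties and the classification}\label{sec:full}
For a simple root $\alpha$, let $P_\alpha$ be the parabolic whose only unmarked
root is $\alpha$.

\begin{proposition}\label{prop:full}
If $G/P_\alpha$ is $D$-affine for every simple root $\alpha$, then $X=G/B$ is
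$D$-affine.
\end{proposition}
\begin{proof}
For $w$ in the Weyl group, let $O_w\subset X\times X$ be the $G$-orbit of
$(B,wB)$. Its codimension is $c(w)=\dim X-\ell(w)$. Using cohomology with
locally closed supports, we claim that
\begin{equation}\label{eq:orbit}
 H^i_{O_w}(X\times X,\cO\boxtimes\omega_X)=0\qquad\text{for }i>c(w).
\end{equation}
The only nonzero local cohomology sheaf of $\cO\boxtimes\omega_X$ along the
diagonal is $D$, in degree $\dim X$. So the case $w=1$ says that $H^i(X,D)=0$
for $i>0$, which is what we need.

We argue by descending induction on $\ell(w)$. For the longest element, $O_w$
is open and affine, being the quotient of $G$ by a maximal torus. Otherwise
choose $s=s_\alpha$ with $\ell(sw)>\ell(w)$, and put $c=c(sw)$. The union
$O_w\cup O_{sw}$ is the preimage of a $G$-orbit $O'\subset X'\times X$, where
$X'=G/P_\alpha$, and $O_w$ is closed in this union. Since $X\to X'$ is a
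$\PP^1$-bundle, we get an exact sequence
\[
 H^{i-1}_{O_{sw}}(X\times X,\cO\boxtimes\omega_X)\longrightarrow
 H^i_{O_w}(X\times X,\cO\boxtimes\omega_X)\longrightarrow
 H^i_{O'}(X'\times X,\cO\boxtimes\omega_X).
\]
Let $i>c(w)=c+1$. The first term vanishes by induction.

For the last term, let $\mathcal H^j$ be the sheaf on $X'$ associated with
\[
 U\longmapsto H^j_{O'\cap(U\times X)}(U\times X,\cO\boxtimes\omega_X).
\]
It is quasi-coherent. It is also a $D_{X'}$-module, because differential
operators in the first variable act on $\cO\boxtimes\omega_X$. A local section
of $G\to X'$ identifies $\mathcal H^j$ locally with
$\cO\otimes H^j_{P_\alpha wB/B}(X,\omega_X)$. The set $P_\alpha wB/B$ is the
union of two Bruhat cells, of codimensions $c$ and $c+1$. Each cell is a
complete intersection in an affine open subset of $X$. Hence $\mathcal H^j=0$
for $j>c+1$. As $X'$ is $D$-affine, the $\mathcal H^j$ have no higher
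cohomology. The Leray spectral sequence shows that the last term vanishes,
which proves \eqref{eq:orbit}.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}]
The varieties in items (1)--(3) of Theorem~\ref{thm:A} are $D$-affine by
Section~\ref{sec:stable} and Propositions~\ref{prop:quadric}
and~\ref{prop:adjoint}. They include both varieties $G/P_\alpha$ for each
simple group of rank two. Proposition~\ref{prop:full} gives item (4), and
Proposition~\ref{prop:formal}(2) gives all products.

Now let $X$ be a flag variety that is not such a product. Then some simple
factor has a marked root that is not extremal, or is an incidence variety with
$n\ge3$. So $X$ projects onto a flag variety covered by
Proposition~\ref{prop:maximal} or~\ref{prop:incidence}. The preimage of the
Schubert variety found there is a Schubert variety $Y\subset X$ of the same
codimension. By Kempf vanishing on the fibers, the local cohomology groups of
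$\cO$ are unchanged. Thus $H^i_Y(X,\cO)\ne0$ for some $i>\codim Y$. Together
with Proposition~\ref{prop:formal}(4), this proves Theorem~\ref{thm:A} and
Theorem~\ref{thm:B}(1).

For such an $X$, Proposition~\ref{prop:formal}(1) gives $\EE^i(\cO,\cO)\ne0$
for some $i>0$. All sufficiently late terms of the limit \eqref{eq:stable} are
then nonzero, which is Theorem~\ref{thm:B}(2).
\end{proof}

\section{Concluding remarks}
The list in Theorem~\ref{thm:A} does not depend on $p$, but our proof treats
the small primes separately. Theorem~\ref{thm:B}(1) is deduced from the
classification. A direct proof of it might explain this independence.

We have considered only reduced parabolic subgroups. The arguments do not
classify the $D$-affine homogeneous spaces with nonreduced stabilizer, and they
do not address whether a smooth projective $D$-affine variety must be
homogeneous.

\appendix
\section{The adjoint variety in characteristic two}\label{app:two}
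We keep the notation of Section~\ref{sec:G2} and take $p=2$. The Casimir
element is no longer available, so we compute the pushforwards. Put
$\cW=\ker(V\otimes\cO\to\cU^\vee)$, and set
\begin{gather*}
 (\cP_1,\dots,\cP_5)=\bigl(\cU(-2),\ \cO(-2),\ \cU(-1),\ \cO(-1),\ \cU\bigr),\\
 \cT=\cO(-2)\oplus\cW^\vee(-2)\oplus\cU(-1)\oplus\cW(-1)\oplus\cO(-1).
\end{gather*}
In characteristic zero, the $\cP_j$ together with $\cO$ form Kuznetsov's
exceptional collection \cite{Kuznetsov}. The duality
$A^\dagger=A^\vee\otimes\omega_X$ commutes with $F_*$ and reverses both lists.
In characteristic two we also have
\begin{equation}\label{eq:two}
 0\to F^*\cU^\vee\to E(2,0)\to\cO(1)\to0
 \qquad\text{and}\qquad \cU^\vee\otimes F^*\cU^\vee\cong E(3,0).
\end{equation}

We use two standard rules for line bundles on $G/B$, valid for a simple root
$\gamma$. If $\langle\lambda,\gamma^\vee\rangle=-1$, then $\cO(\lambda)$ has no
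cohomology. If $\langle\lambda,\gamma^\vee\rangle=-2$, then
$H^i(\cO(\lambda))=H^{i-1}(\cO(\lambda+\gamma))$. By the first rule and Kempf
vanishing,
\begin{equation}\label{eq:rule}
 H^i(X,E(a,b))=0\qquad\text{for }i>0\text{ and }b\ge-1.
\end{equation}

\begin{lemma}\label{lem:collection}
The $\cP_j$ form a strong exceptional collection, and the triangulated category
they generate contains $\mathscr I$. Moreover $H^*(X,\cT)=0$, and
$\Ext^i(\cT,\cT)=0$ for $i>0$.
\end{lemma}
\begin{proof}
The bundles $\cU$ and $\cO(-1)$ have no cohomology. By Serre duality, neither
do $\cU(-2)$ and $\cO(-2)$. The second rule moves $(1,-2)$ to $(-2,0)$ and then
to $(0,-1)$, so $\cU(-1)$ has no cohomology either. Thus no object of the
generated category has cohomology. The filtrations of $V\otimes\cO(-1)$,
$V\otimes\cO(-2)$ and $V\otimes\cU(-1)$ place $E(2,-2)$, $E(2,-3)$ and
$E(3,-3)$ in this category. By \eqref{eq:two} it contains all of $\mathscr I$.

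For $j>l$, the bundle $\cP_j^\vee\otimes\cP_l$ is one of $\cO(-1)$, $\cU$,
$\cU(-1)$, $\cU\otimes\cU$ and $\cU\otimes\cU(-1)$. These lie in $\mathscr I$,
so they have no cohomology. For $j\le l$ there is no higher cohomology, by
\eqref{eq:CG} and \eqref{eq:rule}. The same filtrations give
$\Hom(\cU,\cU)=k$. So the collection is strong and exceptional.

The summands of $\cT$, in the displayed order, are obtained by mutating $\cP_1$
past $\cP_2$ and $\cP_5$ past $\cP_4$. They therefore form an exceptional
collection. Up to $\dagger$, the new extension groups in the forward direction
are the cohomology groups of $\cW(1)$, $\cU^\vee\otimes\cW$, $\cW\otimes\cW(1)$
and $\cW^\vee$. The first three bundles have no higher cohomology, by
\eqref{eq:CG}, \eqref{eq:V} and \eqref{eq:rule}. Nor does the last, which is
$(V^*\otimes\cO)/\cU$.
\end{proof}

\begin{lemma}\label{lem:twoclosed}
We have $\add F_*\cT=\add\cT$ and $F_*\cU\in\add\cT$. Furthermore
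\[
 C_1\cong\cO(-1)^{\oplus14}\oplus\cU^{\oplus6}\oplus\cW^\vee(-1).
\]
\end{lemma}
\begin{proof}
Let $A$ be one of $\cO(-1)$, $\cU(-1)$ and $\cO(-2)$, and put $M=F_*A$. Then
$\Ext^i(\cP_j,M)=H^i(A\otimes F^*\cP_j^\vee)$.

For $j\le4$, the bundle $A\otimes F^*\cP_j^\vee$ is $\cO(b)$, $E(1,b)$,
$E(3,b)$ or $(F^*\cU^\vee)(b)$, with $b\ge0$. None of these has higher
cohomology. For the last one, this amounts to the surjectivity of
$H^0(E(2,b))\to H^0(\cO(b+1))$. When $b=0$ the map sends a product $vv'$ of
sections of $\cU^\vee$ to $v\wedge v'$, so it is nonzero. Its target is the
$14$-dimensional module, which is simple in characteristic two. The case $b>0$
follows by projective normality.

For $j=5$ the three bundles are $(F^*\cU^\vee)(-1)$, $E(3,-2)$ and
$(F^*\cU^\vee)(-2)$. By \eqref{eq:two} and the identity $(3,-2)=-\beta$, the
first two have cohomology $k$ in degree one only. The third lies in
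$\mathscr I$ and has none.

By Lemmas~\ref{lem:closed} and~\ref{lem:collection}, $M$ is represented by a
bounded complex of sums of the $\cP_j$. Choose it minimal, so that every nonzero
component of the differential strictly increases $j$. A copy of $\cP_j$ in
degree $i$ on which the differential vanishes gives a nonzero class in
$\Ext^i(\cP_j,M)$. This applies to all terms of top degree and to all copies of
$\cP_5$. So the complex ends in degree at most one, and its term of degree one
consists of all the copies of $\cP_5$. The same reasoning applies to
$M^\dagger=F_*A^\dagger$. The complex therefore has the form
\[
 \cP_1^{\oplus r}\longrightarrow
 \cP_2^{\oplus x}\oplus\cP_3^{\oplus y}\oplus\cP_4^{\oplus z}
 \longrightarrow\cP_5^{\oplus s},
\]
with $s=\dim\Ext^1(\cP_5,M)$ and $r=\dim\Ext^1(\cP_5,M^\dagger)$.

Since $\Ext^1(\cP_4,M)=0$, the induced map $k^z\to V^{\oplus s}$ is onto. Hence
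the subcomplex $\cP_4^{\oplus z}\to\cP_5^{\oplus s}$ is quasi-isomorphic to
$\cW(-1)^{\oplus s}\oplus\cO(-1)^{\oplus(z-7s)}$, and $z-7s=h^0(A(2))$. Dually,
the quotient complex $\cP_1^{\oplus r}\to\cP_2^{\oplus x}$ is quasi-isomorphic
to $\cW^\vee(-2)^{\oplus r}\oplus\cO(-2)^{\oplus(x-7r)}$, and
$x-7r=h^0(A^\dagger(2))$. So $M$ is an iterated extension of summands of $\cT$.
These extensions split by Lemma~\ref{lem:collection}. For $A=\cO(-1)$ we have
$s=1$ and $r=0$, and counting ranks gives
\begin{equation}\label{eq:decomp}
 F_*\cO(-1)\cong\cO(-1)^{\oplus14}\oplus\cW(-1)\oplus\cU(-1)^{\oplus6}
 \oplus\cO(-2).
\end{equation}
Applying $\dagger$ gives $F_*\cO(-2)$, and twisting that by $\cO(1)$ gives
$F_*\cO$. This proves the formula for $C_1$. Every summand of $\cT$ occurs in
\eqref{eq:decomp} or in its dual.

It remains to push forward $\cU$ and $\cW(-1)$. On $G/B$, the Frobenius
pushforward of the line bundle of weight $(p-1)\rho$ is trivial
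\cite[II.3.19]{Jantzen}. As $(1,-1)=\rho+2(0,-1)$, we get
$F_*\cU\cong\cO(-1)^{\oplus64}$. The sequence
\[
 0\to F_*\cW(-1)\to V\otimes F_*\cO(-1)\to F_*\cU\to0
\]
then splits, since $\Ext^1(\cO(-1),F_*\cW(-1))=H^1(\cW(1))=0$.
\end{proof}

\begin{proposition}\label{prop:two}
For $p=2$, the adjoint variety of $G_2$ is $D$-affine.
\end{proposition}
\begin{proof}
The two lemmas give $\EE^i(\cT\oplus\cU,\cT)=0$ for $i>0$. We first extend this
to
\begin{equation}\label{eq:Tacyclic}
 H^i(X,\cT\otimes\cM)=0\qquad\text{for all $i>0$ and all $D$-modules }\cM.
\end{equation}
Suppose this fails, and let $i>0$ be the largest degree in which it does. Then
$H^i(X,\cT\otimes-)$ is right exact on $D$-modules. If $A$ is a subbundle of
$A'$, then $D\otimes A^\vee$ is a quotient of $D\otimes A'^\vee$. So
$\EE^i(A,\cT)=0$ for every subbundle $A$ of a sum of copies of $\cU$.

By \eqref{eq:V}, $\cW^\vee(-1)$ has a filtration with quotients
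$(\Sym^2\cU^\vee)^\vee$ and $\cU$. The former is a subbundle of
$\cU\otimes\cU\subset V^*\otimes\cU$. Hence $\EE^i(C_1,\cT)=0$. Since
$\add F_*\cT=\add\cT$, we get $\EE^i(F^j_*C_1,\cT)=0$ for all $j$, and so
$\EE^i(C_e,F^e_*\cT)=0$ for all $e$.

As $H^i(X,\cT)=0$, every class in $\EE^i(\cO,\cT)$ comes from
$\Ext^i(C_e,F^e_*\cT)$ for some $e$. Therefore
$H^i(X,\cT\otimes D)=\EE^i(\cO,\cT)=0$. Every $D$-module is a quotient of a free
one, so $H^i(X,\cT\otimes-)$ vanishes identically. This contradiction proves
\eqref{eq:Tacyclic}.

In particular $\EE^i(A,\cT)=0$ for all bundles $A$ and all $i>0$. Now use the
sequence
\[
 0\to\cU(-1)\to V^*\otimes\cO(-1)\to\cW^\vee(-1)\to0.
\]
Together with Lemma~\ref{lem:twoclosed}, it shows that $F_*C_e$ is the cokernel
of an injection between bundles in $\add\cT$. Hence
$\EE^i(C_e,C_e)=\EE^i(F_*C_e,F_*C_e)=0$ for $i>0$. By \eqref{eq:dropO}, we have
$\EE^i(\cO,\cO)=0$ for $i>0$, and Proposition~\ref{prop:formal}(1) applies.
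\end{proof}

\begin{thebibliography}{99}
\bibitem{Achinger} P.~Achinger, \emph{Frobenius push-forwards on quadrics},
Comm. Algebra \textbf{40} (2012), 2732--2748.
\bibitem{AK} H.~H.~Andersen and M.~Kaneda, \emph{On the $D$-affinity of the flag
variety in type $B_2$}, Manuscripta Math. \textbf{103} (2000), 393--399.
\bibitem{BB} A.~Beilinson and J.~Bernstein, \emph{Localisation de
$\mathfrak g$-modules}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{292}
(1981), 15--18.
\bibitem{Bernstein} J.~Bernstein, \emph{Trace in categories}, in Operator
algebras, unitary representations, enveloping algebras, and invariant theory,
Progr. Math. \textbf{92}, Birkh\"auser, 1990, 417--423.
\bibitem{BK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in
geometry and representation theory}, Progr. Math. \textbf{231}, Birkh\"auser,
2005.
\bibitem{BEH} R.-O.~Buchweitz, D.~Eisenbud and J.~Herzog,
\emph{Cohen--Macaulay modules on quadrics}, in Lecture Notes in Math.
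\textbf{1273}, Springer, 1987, 58--116.
\bibitem{Haastert} B.~Haastert, \emph{\"Uber Differentialoperatoren und
$D$-Moduln in positiver Charakteristik}, Manuscripta Math. \textbf{58} (1987),
385--415.
\bibitem{Jantzen} J.~C.~Jantzen, \emph{Representations of algebraic groups},
second edition, Amer. Math. Soc., 2003.
\bibitem{Kaneda} M.~Kaneda, \emph{On the Frobenius direct image of the structure
sheaf of a homogeneous projective variety}, J. Algebra \textbf{512} (2018),
160--188.
\bibitem{KL} M.~Kashiwara and N.~Lauritzen, \emph{Local cohomology and
$D$-affinity in positive characteristic}, C. R. Math. Acad. Sci. Paris
\textbf{335} (2002), 993--996.
\bibitem{Knorrer} H.~Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface
singularities I}, Invent. Math. \textbf{88} (1987), 153--164.
\bibitem{KLT} S.~Kumar, N.~Lauritzen and J.~F.~Thomsen, \emph{Frobenius
splitting of cotangent bundles of flag varieties}, Invent. Math. \textbf{136}
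(1999), 603--621.
\bibitem{Kuznetsov} A.~Kuznetsov, \emph{Hyperplane sections and derived
categories}, Izv. Math. \textbf{70} (2006), 447--547.
\bibitem{Langer} A.~Langer, \emph{$D$-affinity and Frobenius morphism on
quadrics}, Int. Math. Res. Not. IMRN (2008), rnm145.
\bibitem{Lyle} J.~Lyle, \emph{Frobenius multiplicities and $F$-signatures of
Grassmannians of two-planes}, arXiv:2610.00362.
\bibitem{PS} C.~Peskine and L.~Szpiro, \emph{Dimension projective finie et
cohomologie locale}, Publ. Math. IH\'ES \textbf{42} (1973), 47--119.
\bibitem{Raczka} F.~R\k{a}czka, \emph{$D$-affinity of quadrics revisited},
preprint, 2026.
\bibitem{RSVdB} T.~Raedschelders, \v S.~\v Spenko and M.~Van den Bergh,
\emph{The Frobenius morphism in invariant theory II}, arXiv:1901.10956.
\bibitem{Samokhin} A.~Samokhin, \emph{On the $D$-affinity of flag varieties in
positive characteristic}, J. Algebra \textbf{324} (2010), 1435--1446.
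\end{thebibliography}
\end{document}
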